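# The generic measure-preserving transformation is disjoint from every smooth system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic measure-preserving transformation is disjoint, in the sense of Furstenberg, from all $C^{1+\alpha}$ diffeomorphisms of compact manifolds with absolutely continuous invariant measures. This gives a negative answer to the smooth realization problem for every Hölder exponent and every invariant density, even if factors are allowed. We also find the exact regularity at which the obstruction stops. For every non-Hölder modulus of continuity $\omega$, there is a volume-preserving $C^{1,\omega}$ diffeomorphism that is itself disjoint from all these systems.

## 1. Introduction

A *smooth system* is a triple $(M,\nu,f)$, where $M$ is a compact manifold, $f$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$, and $\nu$ is an invariant probability absolutely continuous with respect to volume. The dimension, the exponent and the density are arbitrary, and $\nu$ need not be ergodic.

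The smooth realization problem, which goes back to von Neumann, asks which abstract transformations have such models. It has been posed for smooth volumes [FK, Problem 7.7] and for measures equivalent to volume [FW].

### Previous results

Kushnirenko [Ku] showed that finite entropy is necessary. Lind and Thouvenot [LT] showed that, for ergodic transformations, it is sufficient if one allows homeomorphisms or singular measures. Growth arguments gave restrictions in related settings. Katok and Thouvenot [KT] found $\mathbb Z^2$-actions with no Lipschitz model. Frączek and Polterovich [FP] set out the aim of finding restrictions on bi-Lipschitz realizations of a single transformation, and proved that a non-rigid transformation has no realization whose Lipschitz constants grow very slowly.

The best result to date is in a September 2026 preprint of OpenAI [O]. It constructs one ergodic zero-entropy transformation that is not *isomorphic* to any $C^\infty$ diffeomorphism preserving a *smooth positive* density. That paper states that it does not assert an obstruction for all measures equivalent to volume.

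### New results

Two systems are *disjoint* if the product measure is their only joining. Disjoint systems have no nontrivial common factor. Let $\mathrm{Aut}$ be the group of Lebesgue-preserving automorphisms of $[0,1]$, with the weak topology.

**Theorem A.** *There is a dense $G_\delta$ subset of $\mathrm{Aut}$ each of whose elements is disjoint from every smooth system.*

Del Junco [dJ] proved that a generic transformation is disjoint from any one ergodic transformation fixed in advance. In Theorem A, a single $G_\delta$ set works for all smooth systems.

**Corollary.**

1. *The transformations that share a nontrivial factor with some smooth system form a meagre set.*
2. *There is a weakly mixing rank-one transformation none of whose nontrivial factors is a factor of a smooth system. In particular, the realization problem for measures equivalent to volume has a negative answer.*
3. *Every entropy in $[0,\infty)$ is attained by a weakly mixing transformation that is not a factor of a smooth system.*

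Part 1 is immediate. Part 2 follows because weak mixing and rank one are generic [H, KS]. For part 3, multiply this example by a Bernoulli shift.

A *modulus* is a concave increasing continuous function $\omega$ with $\omega(0)=0$. A map is $C^{1,\omega}$ if its derivative has modulus of continuity $O(\omega)$.

**Theorem B.** *Let $\omega$ be a modulus that is not $O(t^\alpha)$ as $t\to0$ for any $\alpha>0$. There is a $C^{1,\omega}$ diffeomorphism of a closed $5$-manifold, preserving a smooth volume, that is disjoint from every smooth system.*

Such a map is weakly mixing, since it is disjoint from all circle rotations. Thus conservative $C^{1,\omega}$ dynamics contains measurable isomorphism types absent from $C^{1+\alpha}$ dynamics exactly when $\omega$ is not Hölder. In particular, this holds for $C^1$ and bi-Lipschitz dynamics. We do not decide whether every ergodic transformation of finite entropy has a conservative $C^1$ or bi-Lipschitz model.

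### Method and credit

The basic conflict is the one discovered in [O]. At suitable time scales, the past and future of a smooth system are nearly independent given a little information. An abstract system, however, can satisfy bilinear constraints between past and future at many dyadic lags.

We replace the orbit-switching theorem of [O] by an upper bound for the joint volume of past and future (Theorem 2.1). An upper bound passes to arbitrary densities, and its proof needs no hyperbolic splitting. List decoding then gives disjointness, and we express the obstruction by open conditions.

Lemma 3.1 is the inner-product estimate of Chor and Goldreich [CG]. Theorem B uses the conjugation method of Anosov and Katok [AK], and Vershik's idea of using homoclinic points as digits (see [S]). No result of [O] is used in the proofs.

Logarithms are natural, and $e(x)=e^{2\pi ix}$.

## 2. Past and future of a smooth system

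**Theorem 2.1.** *Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a compact manifold $M$, and let $\nu$ be an invariant probability. There is a constant $C$ with the following property. For every sufficiently large power of two $J$ and every integer $P\ge1$, there exist $n=2^iP$ with $1\le i\le J^3$, a Borel set $G$ with $\nu(G)\ge1-C/J$, and Borel maps $\mathsf a,\mathsf b,\mathsf c$ from $G$ to finite sets, such that:*

1. *If $\mathsf a(y)=\mathsf a(y')$, then $\operatorname{dist}(f^ty,f^ty')\le1/J$ for $0\le t\le n$. The same holds for $\mathsf b$ and $-n\le t\le0$.*
2. *The map $\mathsf c$ takes at most $e^{Cn/J}$ values.*
3. *There are probability vectors $\pi,\pi_c^+,\pi_c^-$ such that, for all $a,b,c$,*
$$\operatorname{vol}\{y\in G:\mathsf a(y)=a,\ \mathsf b(y)=b,\ \mathsf c(y)=c\}\le e^{J^2}\pi(c)\,\pi_c^+(a)\,\pi_c^-(b).$$

The factor $e^{J^2}$ does not depend on $P$. The proof starts from the observation that almost additive derivative growth implies a shadowing estimate.

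**Lemma 2.2.** *Let $A_0,\dots,A_{N-1}$ be real $d\times d$ matrices. Put $B=A_{N-1}\cdots A_0$ and*
$$\Delta=\sum_j\log\det(I+A_j^*A_j)-\log\det(I+B^*B).$$
*Then $\Delta\ge0$, and the operator $L(v_0,\dots,v_N)=(v_{j+1}-A_jv_j)_{0\le j<N}$ has a right inverse of norm at most $e^{(1+\Delta)/2}$.*

*Proof.* Row operations of determinant one turn $L$ into $[-Z\mid I]$, where $Z$ is the block column $(A_0,A_1A_0,\dots,B)$. Hence
$$\det LL^*=\det(I+Z^*Z)\ge\det(I+B^*B).$$
Let $D\ge I$ be the block diagonal part of $LL^*$, whose blocks are $I+A_jA_j^*$. The positive matrix $\Gamma=D^{-1/2}LL^*D^{-1/2}$ has trace equal to its size, and $\det\Gamma\ge e^{-\Delta}$.

The arithmetic–geometric mean inequality gives $\det\Gamma\le1$, so $\Delta\ge0$. It also bounds by $e$ the product of all eigenvalues of $\Gamma$ except the smallest. Therefore $LL^*\ge e^{-1-\Delta}D\ge e^{-1-\Delta}I$. ∎

*Proof of Theorem 2.1.* Assume $\alpha\le1$ and put $d=\dim M$. Constants denoted by $C$ do not depend on $J$ or $P$. If $M$ has boundary, embed it in its double and extend $f$ to a $C^{1+\alpha}$ diffeomorphism between neighbourhoods of $M$. All orbit segments used below stay in these neighbourhoods.

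**Step 1: choice of scale.** Fix finitely many charts $\chi_\kappa$, each defined near the closed ball of radius $3$ in $\mathbb R^d$, such that the images of the unit ball cover $M$. Choose a Borel index $\kappa(y)$ with $\bar y:=\chi_{\kappa(y)}^{-1}(y)$ in the unit ball.

Let $D^t(y)$ be the derivative at $\bar y$ of the local expression $\chi_{\kappa(f^ty)}^{-1}f^t\chi_{\kappa(y)}$. This is a matrix cocycle. The chain rule gives $C_0\ge1$ such that, for every $\ell\ge1$:

- the local expressions of $f^{\pm\ell}$ are defined on the ball of radius $e^{-C_0\ell}$ about $\bar y$;
- on that ball, their derivatives have norm and $\alpha$-Hölder constant at most $e^{C_0\ell}$;
- $f^t$ is $e^{C_0\ell}$-Lipschitz for $|t|\le\ell$.

Put
$$s(\ell)=\int\log\det\bigl(I+D^\ell(y)^*D^\ell(y)\bigr)\,d\nu(y)\in[0,C\ell].$$
Telescope $s(\ell)/\ell$ along the sequence $(2J)^kP$. This gives $\ell=(2J)^kP$ with $1\le k\le J^2$ and
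$$2Js(\ell)-s(2J\ell)\le C\ell/J.\tag{2.1}$$
Set $n=J\ell$. For large $J$ it has the required form.

Write $y_j=f^{j\ell}y$ and $A_j=D^\ell(y_j)$. Let $\Delta(y)\ge0$ be the quantity of Lemma 2.2 for $A_{-J},\dots,A_{J-1}$. Its integral is the left side of (2.1). Thus
$$G=\{y:\Delta(y)\le\ell\}$$
has measure at least $1-C/J$.

**Step 2: linear estimates.** Define $L_\pm(y):\mathbb R^{d(J+1)}\to\mathbb R^{dJ}$ by
$$L_\pm(y)u=\bigl(u_{j+1}-D^{\pm\ell}(y_{\pm j})u_j\bigr)_{0\le j<J}.$$
Let $\Pi_\pm(y)$ be the $(0,0)$ block of the orthogonal projection onto $\ker L_\pm(y)$. Parametrizing the kernel by $u_0$ gives
$$\Pi_\pm(y)=\Bigl(\sum_{j=0}^JD^{\pm j\ell}(y)^*D^{\pm j\ell}(y)\Bigr)^{-1}.\tag{2.2}$$
For two points $y,y'$, put
$$\mathcal L_{y,y'}(u,v)=\bigl(L_+(y)u,\ L_-(y')v,\ u_0-v_0\bigr),\qquad S=\Pi_+(y)+\Pi_-(y').$$
The map $(u,v)\mapsto u_0-v_0$ on $\ker L_+(y)\oplus\ker L_-(y')$, multiplied by its adjoint, equals $S$. Consequently
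$$\min\{|z|:\mathcal L_{y,y'}z=(0,0,\delta)\}=|S^{-1/2}\delta|.\tag{2.3}$$

Let $y\in G$, and consider the equation $\mathcal L_{y,y}(u,v)=(\xi,\eta,\delta)$. Put $w_j=u_j$ for $j\ge0$ and $w_{-j}=v_j$ for $j\ge1$. The equation becomes $v_0=w_0-\delta$, together with
$$w_{j+1}-A_jw_j=\begin{cases}\xi_j,&j\ge0,\\ \delta-A_{-1}\eta_0,&j=-1,\\ -A_j\eta_{-j-1},&j<-1.\end{cases}$$
By Lemma 2.2, $\mathcal L_{y,y}$ has a right inverse of norm at most $\Lambda:=e^{C_1\ell}$, for a constant $C_1\ge C_0$. In particular, for $y\in G$,
$$L_\pm(y)\text{ have right inverses of norm}\le\Lambda,\qquad \Pi_+(y)+\Pi_-(y)\ge\Lambda^{-2}I.\tag{2.4}$$
Since $\Lambda\ge e^{2J}$, it exceeds any fixed polynomial in $J$ once $J$ is large. We use this without further comment.

Conversely, suppose $y,y'\in G$ and $S\ge\frac14\Lambda^{-2}I$. Solve the two one-sided equations using (2.4), and correct the value of $u_0-v_0$ using (2.3). This shows that
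$$\mathcal L_{y,y'}\text{ has a right inverse of norm}\le\Lambda^3.\tag{2.5}$$

**Step 3: the labels.** Put $r=\Lambda^{-10/\alpha}$. Let $\mathsf a(y)$ record, for $0\le j\le J$, the index $\kappa(y_j)$ and the cube of the grid $r\mathbb Z^d$ containing $\bar y_j$. Define $\mathsf b(y)$ in the same way using $y_{-j}$. Assertion 1 holds because $C\Lambda r\le1/J$.

For each value $a$ of $\mathsf a$ on $G$, choose a representative $y^a\in G$. Put $x_a=\overline{y^a}$ and $\Pi_a=\Pi_+(y^a)$. Define $y^b$, $x_b$ and $\Pi_b=\Pi_-(y^b)$ similarly.

If $y\in G$ and $\mathsf a(y)=a$, then
$$\|L_+(y)-L_+(y^a)\|\le\Lambda(\sqrt d\,r)^\alpha\le\Lambda^{-8}.$$
By (2.4), a unit vector in either kernel is within $\Lambda^{-7}$ of the other kernel. Hence
$$\|\Pi_+(y)-\Pi_a\|\le\Lambda^{-6},\tag{2.6}$$
and the same holds for the past.

The *class* of $a$ consists of the index $\kappa(y^a)$, the grid cube of side $r\Lambda^{-4}$ containing $x_a$, and the grid cube of side $\Lambda^{-4}$ in matrix space containing $\Pi_a$. Define the class of $b$ likewise. Let $\mathsf c(y)$ be the pair of classes of $\mathsf a(y)$ and $\mathsf b(y)$. It takes at most $\Lambda^C$ values, which proves assertion 2.

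For $c\in\mathsf c(G)$, let $\mathcal A_c\times\mathcal B_c$ be the rectangle of all label pairs with these classes. Call a pair *admissible* if it lies in one of these disjoint rectangles. Each rectangle contains at least one pair realized by a point of $G$.

The matrix $S_{ab}=\Pi_a+\Pi_b$ varies by at most $2d\Lambda^{-4}$ on a rectangle. Thus (2.4) and (2.6) give
$$S_{ab}\ge\tfrac14\Lambda^{-2}I,\qquad S_{a'b'}\le2S_{ab}\tag{2.7}$$
for any two pairs in the same rectangle.

**Step 4: a volume estimate.** Fix an admissible pair $(a,b)$. Its two labels have the same chart $\chi_\kappa$ at time zero. Put
$$\mathcal L=\mathcal L_{y^a,y^b},\qquad \delta_{ab}=x_b-x_a,\qquad \rho=r\sqrt{2d(J+1)}.$$
Let $g_j$ be the local expression of $f^\ell$ at $y^a_j$, and define
$$F_+(u)_j=\overline{y^a_{j+1}}+u_{j+1}-g_j\bigl(\overline{y^a_j}+u_j\bigr).$$
Define $F_-$ in the same way using $f^{-\ell}$ and $y^b$. For $z=(u,v)$ with $|z|<100\rho$, put
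$$F(z)=\bigl(F_+(u),F_-(v),u_0-v_0\bigr).$$
A solution of $F(z)=(0,0,\delta_{ab})$ describes the true orbit of $\chi_\kappa(x_a+u_0)$. This orbit follows $y^a$ in the future and $y^b$ in the past, with displacements $z$. Let $O_t(a,b)\subset M$ be the set of initial points of solutions with $|z|<t$.

We have $F(0)=0$ and $\|DF-\mathcal L\|\le\Lambda(100\rho)^\alpha\le\Lambda^{-8}$. Let $\mathcal R$ be the right inverse from (2.5), and put
$$\Psi=\mathrm{id}+\mathcal R(F-\mathcal L).$$
Then $\mathcal L\Psi=F$, $\Psi(0)=0$ and $\|D\Psi-I\|\le\Lambda^{-5}$. Thus $\Psi$ is a $C^1$ embedding with Jacobian in $[1/2,2]$. For $t\le100\rho$, the image of the ball of radius $t$ lies between the balls of radii $t/2$ and $2t$.

Both $z\mapsto(u_0,F(z))$ and $z\mapsto(u_0,\mathcal Lz)$ are injective with Jacobian $\pm1$, by their triangular form. Use them as coordinates on the source and target of $\Psi$, respectively. Then $\Psi$ preserves the second coordinate. On each level set, the induced map of the $u_0$ coordinate therefore has absolute Jacobian in $[1/2,2]$. It follows that
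$$C^{-1}V_{t/2}\le\operatorname{vol}O_t(a,b)\le CV_{2t},\tag{2.8}$$
where $V_t$ is the Lebesgue measure of $\{u_0:\mathcal Lz=(0,0,\delta_{ab}),\ |z|<t\}$.

By (2.2) and (2.3), this set is an ellipsoid with
$$V_t=c_d\bigl(t^2-|S_{ab}^{-1/2}\delta_{ab}|^2\bigr)_+^{d/2}\,\Omega_{ab}.$$
Here $c_d$ is the volume of the unit ball, and
$$\Omega_{ab}=\det(\Pi_a^{-1}+\Pi_b^{-1})^{-1/2}=\Bigl(\frac{\det\Pi_a\,\det\Pi_b}{\det S_{ab}}\Bigr)^{1/2}.\tag{2.9}$$

**Step 5: conclusion.** Every point of $G$ with labels $(a,b)$ lies in $O_\rho(a,b)$. Hence
$$\operatorname{vol}\{y\in G:\mathsf a(y)=a,\ \mathsf b(y)=b\}\le C\rho^d\Omega_{ab}.\tag{2.10}$$
If such a point exists, applying $\Psi$ to its displacement vector gives $|S_{ab}^{-1/2}\delta_{ab}|\le2\rho$.

The vector $\delta_{ab}$ varies by at most $2\sqrt d\,r\Lambda^{-4}$ on a rectangle. By (2.7), we obtain $|S_{ab}^{-1/2}\delta_{ab}|\le4\rho$ for *every* admissible pair. So (2.8) gives, for every admissible pair,
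$$\operatorname{vol}O_{10\rho}(a,b)\ge C^{-1}\rho^d\Omega_{ab}.$$

A given point lies in at most $(CJ)^{CJ}$ of the sets $O_{10\rho}(a,b)$. Indeed, at each of the $2(J+1)$ positions there are at most $(C\sqrt J)^d$ choices of chart and nearby grid cube. Therefore the numbers
$$Z_c=\sum_{(a,b)\in\mathcal A_c\times\mathcal B_c}\rho^d\Omega_{ab}$$
satisfy $\sum_cZ_c\le(CJ)^{CJ}$.

Take $\pi(c)$ proportional to $Z_c$. Take $\pi_c^+(a)$ proportional to $(\det\Pi_a)^{1/2}$ on $\mathcal A_c$, and $\pi_c^-(b)$ proportional to $(\det\Pi_b)^{1/2}$ on $\mathcal B_c$. By (2.7) and (2.9),
$$\rho^d\Omega_{ab}\le2^dZ_c\,\pi_c^+(a)\,\pi_c^-(b).$$
Together with (2.10), this proves assertion 3 for large $J$. ∎

## 3. An open obstruction

Let $W$ be a finite set. A relation $\mathcal R\subset W\times W$ is *$\gamma$-sparse* if
$$\sum_{(w,w')\in\mathcal R}\rho(w)\rho'(w')\le\gamma$$
for all $\rho,\rho':W\to[0,|W|^{-2/3}]$ whose total masses are at most $1$.

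**Lemma 3.1.** *Fix a prime $p$, a finite set $E$, and maps $u,v:E\to\mathbb F_p$. Let $Z\subset\mathbb F_p^D$ satisfy $|Z|\ge p^{D-1}$, and put $W=Z\times E$. If $|Z|$ is large enough, the relation*
$$\{((z,\mathbf e),(z',\mathbf e')):z\cdot z'=u(\mathbf e')-v(\mathbf e)\}$$
*is $2/p$-sparse.*

*Proof.* Write the indicator of the relation as an average of additive characters of $\mathbb F_p$. The trivial character contributes at most $1/p$.

For $t\ne0$, the matrix $(e(t\,z\cdot z'/p))_{z,z'}$ has norm at most $p^{D/2}$. Summing $\rho$ over $E$ against a unimodular factor gives a vector with $\ell^1$ norm at most $1$ and $\ell^\infty$ norm at most $|E||W|^{-2/3}$. The same holds for $\rho'$. The nontrivial characters thus contribute at most
$$p^{D/2}|E||W|^{-2/3}\le p^{1/2}|E||Z|^{-1/6},$$
which tends to zero. ∎

Give $\mathbb R^B$ the normalized inner product $\langle v,v'\rangle=B^{-1}\sum_tv_tv'_t$. For a function $h$ on a system $(X,\mu,T)$, write $h^B(x)=(h(T^tx))_{0\le t<B}$.

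**Definition 3.2.** Let $h:X\to[-1,1]$ be measurable and $0<\varepsilon<1$. An *$\varepsilon$-certificate* for $(T,h)$ consists of:

- integers $P\ge B\ge1/\varepsilon$;
- a finite alphabet $W$ with $m:=\log|W|\ge1/\varepsilon$, and a measurable map $w_0:X\to W$;
- a power of two $J\ge\max\{1/\varepsilon,\ P/(\varepsilon m)\}$, for which we write $K=J^3$;
- nonempty sets $\mathcal C_w\subset\mathbb R^B$ for $w\in W$, and $e^{-K}$-sparse relations $\mathcal R_1,\dots,\mathcal R_K$ on $W$.

With $w_k=w_0\circ T^{kP}$, we require three conditions.

**(C1)** Vectors in the sets $\mathcal C_w$ have norm at most $2$. If $v\in\mathcal C_w$, $v'\in\mathcal C_{w'}$ and $w\ne w'$, then $|\langle v,v'\rangle|\le\varepsilon$. Moreover,
$$\int\operatorname{dist}\bigl(h^B(x),\mathcal C_{w_0(x)}\bigr)\,d\mu(x)<\varepsilon.$$

**(C2)** The Shannon entropy satisfies $H(w_0,\dots,w_{N-1})>(1-\varepsilon)Nm$, where $N=2^{K+1}$.

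**(C3)** $\mu\{(w_0,w_{2^i})\in\mathcal R_i\}>1-\varepsilon$ for $1\le i\le K$.

Let $U(h,\varepsilon)$ be the set of $T$ for which $(T,h)$ has an $\varepsilon$-certificate. This set is weakly open: with the data fixed, the integral, entropy and probabilities above depend continuously on $T$.

**Proposition 3.3.** *Suppose $T\in U(h,\varepsilon)$ for arbitrarily small $\varepsilon$. Let $\mathbb P$ be a joining of $T$ with a smooth system $(M,\nu,f)$. Then*
$$\int h(x)\varphi(y)\,d\mathbb P(x,y)=0$$
*for every real Lipschitz function $\varphi$ on $M$.*

*Proof.* Otherwise we may assume that $|\varphi|\le1$ and that the integral equals $4\delta>0$. Let $F$ be the $L^1(\mathbb P)$ limit of the ergodic averages of $h\otimes\varphi$. The set $\{F\ge3\delta\}$ has probability at least $\delta$.

Take an $\varepsilon$-certificate. Below, $o(1)$ tends to zero with $\varepsilon$, uniformly in all indices. Apply Theorem 2.1 with the certificate's $J$ and $P$, and write $n=\tau P$ with $\tau=2^i$. Remove from $G$ the points where $d\nu/d\mathrm{vol}>J$. We still have $\nu(G)=1-o(1)$. Give $\mathsf c$ one extra value outside $G$.

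*Short lists.* Choose a point $y^a$ with each future label $a$. For $0\le k<\tau$, put
$$\mathcal S_k(a)=\{w:\langle v,\varphi^B(f^{kP}y^a)\rangle\ge\delta\text{ for some }v\in\mathcal C_w\}.$$
For $-\tau\le k<0$, define $\mathcal S_k(b)$ in the same way using past labels.

If a list has $l$ letters, sum one witnessing vector for each letter. By (C1), $l^2\delta^2\le4l+\varepsilon l^2$. For small $\varepsilon$, every list therefore has at most $l_0=8/\delta^2$ letters.

For every $k$, the function $\langle h^B(T^{kP}x),\varphi^B(f^{kP}y)\rangle$ is within $o(1)$ of $F$ in $L^1(\mathbb P)$. Combine this with (C1) and assertion 1 of Theorem 2.1. For each $k\in[-\tau,\tau)$, outside an event of probability $o(1)$,
$$F(x,y)\ge3\delta\quad\Longrightarrow\quad y\in G\text{ and }w_k(x)\text{ is in the }k\text{-th list of }y.\tag{3.1}$$

*Most letters are light.* For $k\ge0$, define
$$\rho_{c,k}(w)=l_0^{-1}\sum_a\pi_c^+(a)\,\mathbf 1\{w\in\mathcal S_k(a)\}.$$
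For $k<0$, use $\pi_c^-$ and past labels. For the extra value of $c$, put $\rho_{c,k}=0$. Each $\rho_{c,k}$ has total mass at most $1$.

Call $w$ *heavy* for $(c,k)$ if $\rho_{c,k}(w)>|W|^{-2/3}$, and *light* otherwise. There are at most $|W|^{2/3}$ heavy letters. Let $\beta_k$ be the probability that $w_k(x)$ is heavy for $(\mathsf c(y),k)$. Then
$$H(w_k\mid\mathsf c)\le\log2+m-\beta_km/3.$$
Since $2\tau$ divides $N$, condition (C2), stationarity and subadditivity give
$$(1-\varepsilon)2\tau m\le H(w_{-\tau},\dots,w_{\tau-1})\le H(\mathsf c)+\sum_{k=-\tau}^{\tau-1}\bigl(\log2+m-\beta_km/3\bigr).$$
Here $H(\mathsf c)\le1+C\tau P/J\le1+C\varepsilon\tau m$. So the average of the $\beta_k$ is $o(1)$. Choose $k\in[0,\tau)$ with $\beta_{k-\tau}+\beta_k=o(1)$.

*The contradiction.* Let $G'$ be the set of $y\in G$ for which there is a pair
$$(w,w')\in\mathcal R_i\cap\bigl(\mathcal S_{k-\tau}(\mathsf b(y))\times\mathcal S_k(\mathsf a(y))\bigr),$$
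with $w$ light for $(\mathsf c(y),k-\tau)$ and $w'$ light for $(\mathsf c(y),k)$. By (3.1), (C3) and the choice of $k$, we have $\nu(G')\ge\delta-o(1)$.

On the other hand, assertion 3 of Theorem 2.1 and sparseness give
$$\nu(G')\le Je^{J^2}l_0^2\sum_c\pi(c)\sum_{\substack{(w,w')\in\mathcal R_i\\ \text{both light}}}\rho_{c,k-\tau}(w)\rho_{c,k}(w')\le Je^{J^2}l_0^2e^{-J^3}=o(1).$$
This is a contradiction. ∎

## 4. Proof of Theorem A

Let $h=\mathbf 1_I-\mu(I)$, where $I$ is a dyadic interval. We show that $U(h,\varepsilon)$ is dense. The intersection over all $I$ and all $\varepsilon=1/j$, $j\ge2$, is then a dense $G_\delta$. By Proposition 3.3, its elements have only product joinings with smooth systems.

Fix a nonempty open subset of $\mathrm{Aut}$. By the weak approximation theorem [H], it contains a set of the form
$$\Bigl\{T:\sum_{s\in\mathbb Z/q}\mu(TI_s\triangle I_{s+1})<\eta\Bigr\}.\tag{4.1}$$
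Here $(I_s)$ is a cyclic enumeration of the dyadic intervals of length $1/q$. We may take $q$ so large that $h$ is constant on each $I_s$. Thus $h$ becomes a mean-zero function on $\mathbb Z/q$.

Choose, in order, a multiple $b>2/\eta$ of $q$, an integer $Q>2/\varepsilon$, a power of two $J\ge6Qb/\varepsilon^3$, and a prime $p\ge2e^K$, where $K=J^3$. Finally, let $D$ be large.

*The letters.* Let $(z_k)_{k\in\mathbb Z}$ be independent and uniform in $\mathbb F_p^D$. Put
$$w_k=\bigl(z_k,\ (z_{k-2^i}\cdot z_k)_{1\le i\le K}\bigr)\in W:=\mathbb F_p^D\times\mathbb F_p^K.$$
For large $D$, this process satisfies (C2). By Lemma 3.1, it satisfies (C3) with probability one.

*The code.* Put $R=\lceil5m/\varepsilon^2\rceil$, $B=Rb$ and $P=QB$. Then $J\ge P/(\varepsilon m)$.

Assign to each letter a random word of length $B$ over $\mathbb Z/q$. It consists of $R$ runs $s,s+1,\dots,s+b-1$, with all starting values independent and uniform. Let $\mathcal C_w$ consist of the images under $h$ of the cyclic shifts of the word assigned to $w$.

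Fix distinct letters and a shift of each word, and condition on the second word. The inner product is then an average of $R$ independent mean-zero variables in $[-1,1]$. By Hoeffding's inequality, the probability that any such inner product exceeds $\varepsilon$ in absolute value is at most
$$2|W|^2B^2e^{-\varepsilon^2R/2}\le2B^2e^{-m/2}<1$$
for large $D$. Fix an assignment for which none does.

*The transformation.* Let $T$ be the tower of height $P$ over the Bernoulli shift $(z_k)$. Give each point the letter $w_0$ of its base point. Label the levels above that base point by $Q$ repetitions of the word assigned to $w_0$.

Except on the last $B$ levels, $h^B(x)$ belongs to $\mathcal C_{w_0(x)}$. The integral in (C1) is therefore at most $2/Q<\varepsilon$.

Each symbol $s$ labels a set of measure exactly $1/q$. Identify the tower with $[0,1]$ so that this set becomes $I_s$. The symbol increases by one except at the ends of runs, so the sum in (4.1) is at most $2/b<\eta$. Hence $U(h,\varepsilon)$ meets the given open set. ∎

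## 5. Proof of Theorem B

Let
$$A=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad\lambda=3+2\sqrt2,$$
and let $e_u,e_s$ be unit eigenvectors for $\lambda,\lambda^{-1}$. Put
$$\Sigma=(\mathbb T^2\times\mathbb R)\big/\bigl((y,t)\sim(Ay,t-1)\bigr),\qquad M'=\mathbb T\times\Sigma,\qquad M=\mathbb T\times M'.$$
Points of $M$ are written $(\theta,x)=(\theta,s,[y,t])$, and the volume is $d\theta\,ds\,dy\,dt$. We call $t$ the *height*. Let $\mathsf R_a$ be the rotation $\theta\mapsto\theta+a$.

Let $\mathcal X$ be the $C^{1,\omega}$ closure of the maps $H\mathsf R_aH^{-1}$, where $a\in\mathbb Q$ and $H$ is a $C^\infty$ volume-preserving diffeomorphism. This is a complete metric space. Its elements have Jacobian one and degree one, so they are volume-preserving diffeomorphisms. Each such $H$ acts on $\mathcal X$ by conjugation as a homeomorphism, and convergence in $\mathcal X$ implies weak convergence.

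**Proposition 5.1.** *Let $h:M\to[-1,1]$ be smooth with mean zero, let $a\in\mathbb Q$, and let $0<\varepsilon<1$. Every neighbourhood of $\mathsf R_a$ in $\mathcal X$ meets $U(h,\varepsilon)$.*

Applying this to all the functions $h\circ H$ shows that the open set $U(h,\varepsilon)\cap\mathcal X$ is dense. Take countably many $h$ spanning a dense subspace of the mean-zero functions in $L^2$. Baire's theorem and Proposition 3.3 then give Theorem B.

To prove Proposition 5.1, we build a slow flow that stores letters in the coordinate $y$. During most of each period it displays a codeword for the current letter. It then enforces the relations (C3) by translations at exponentially small scales, and moves to the next letter.

Put $\eta=(\varepsilon/10)^2$.

### 5.1. Preparing the observable

We may replace $h$ by $h\circ H$ if $H$ commutes with $\mathsf R_a$. We use this to make the averages of $h$ over the $y$-tori small in $L^2$. Work in the fundamental domain $0\le t<1$, and write $h=\sum_lh_l(x)e(l\theta)$.

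Approximate $h_0$ by a mean-zero simple function. Some measure-preserving automorphism of $M'$ turns this simple function into a function of $y$ alone. We now use a standard fact [AK, §1]: on a closed connected manifold of dimension at least two, smooth volume-preserving diffeomorphisms are weakly dense among all measure-preserving automorphisms. It gives a smooth volume-preserving $G$ for which $h_0\circ G$ has arbitrarily small torus averages.

Take
$$H(\theta,x)=\bigl(\theta+n\,\phi(t)\cos2\pi y_1,\ G(x)\bigr),$$
where $\phi$ is smooth, positive on $(0,1)$ and flat at the endpoints. As $n\to\infty$, the torus averages of the terms with $l\ne0$ tend to zero, by the Riemann–Lebesgue lemma.

After this replacement, subtract the torus average, take a Fejér mean in $y$, and cut off near $t=0,1$. We obtain a smooth real function
$$\psi=\sum_{k\in\mathcal K}\psi_k(\theta,s,t)\,e(k\cdot y)\qquad(0\le t<1),$$
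where $\mathcal K\subset\mathbb Z^2\setminus\{0\}$ is finite and nonempty, and
$$|\psi_k|\le1,\qquad|\psi|\le2,\qquad\|h-\psi\|_2\le\eta.$$

### 5.2. The form of the perturbation

Let $q$ be a denominator of $a$. Choose a smooth $1/q$-periodic function $\chi(\theta)$ with mean zero that equals $1$ on a set of measure at least $1-\eta$. For a smooth divergence-free field $Y$ on $M'$, with flow $Y^t$, put
$$f(\theta,x)=\bigl(\theta+a,\ Y^{\chi(\theta)/P}x\bigr).\tag{5.1}$$
This map belongs to $\mathcal X$. Indeed, let $\tilde\chi$ be a primitive of $\chi$, and put $H_b(\theta,x)=(\theta,Y^{\tilde\chi(\theta)/(bP)}x)$. Then $H_b\mathsf R_{a+b}H_b^{-1}\to f$ in $C^\infty$ as $b\to0$ through the rationals.

Choose the parameters in this order:

1. A large integer $R$, depending only on $\varepsilon$ and $\mathcal K$ (see §5.6). Put $R'=R\lceil1/\eta\rceil$.
2. A large multiple $Q$ of $R'$, depending on the prescribed neighbourhood of $\mathsf R_a$.
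3. A power of two $J\ge2Q/\varepsilon$ and a prime $p\ge2e^K$, where $K=J^3$.
4. A large integer $\sigma$. Put $L=12(K+1)\sigma$, $P=QL$ and $B=RP/R'$.

From now on, $o(1)$ refers to $\sigma\to\infty$. Implied constants may depend on the earlier parameters.

Our field will be
$$Y=\partial_s+L\vartheta'(s)\,\partial_t+V,$$
with $V$ tangent to the $y$-tori. To define $\vartheta$, divide $[0,1]$ into $R'$ equal slots.

- In each of the first $R'-1$ slots, $\vartheta$ begins and ends with a plateau at $0$. It rises affinely from $2$ to $3$ on a *display interval* occupying the proportion $1-\eta$ of the slot.
- In the last slot, $\vartheta$ has successive plateaus at $0$, $\sigma/L$, $-\sigma/L$ and $1$.

Choose $\vartheta$ smooth, with $C^3$ norm bounded in terms of $R'$ and $\eta$ only. Also fix a smooth $\zeta:\mathbb T\to[0,1]$, supported in the display intervals, with $\int(1-\zeta)\le3\eta$.

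An orbit starting at $(0,[y,t_0])$, with $0\le t_0<1$, has lifted height $t_0+L\vartheta(s)$ at time $s\in[0,1]$. Its lifted $y$ coordinate changes only through $V$.

### 5.3. Letters and look-ups

Let $Z$ be the set of squares of the $n_0\times n_0$ grid on $\mathbb T^2$, where $n_0=\lfloor\lambda^{L/4}\rfloor$. Let $z(y)$ be the square containing $y$. Identify $Z$ with a subset of $\mathbb F_p^D$, where $p^{D-1}\le|Z|\le p^D$.

Define the digit $\mathfrak d(y)=\lfloor py_1\rfloor\in\mathbb F_p$. For $1\le i\le K$, put
$$r_i=L/4+3i\sigma,\qquad T_i=2^{i-1}L+r_i.$$
Note that $r_K=L/2-3\sigma$. The letter of $y$ is
$$w(y)=\bigl(z(y),\ (\mathfrak d(A^{r_i}y))_i,\ (\mathfrak d(A^{-r_i}y))_i\bigr)\in W:=Z\times\mathbb F_p^{2K}.$$
For large $\sigma$, we have $L/2\le m\le L\log\lambda$, so the size requirements of Definition 3.2 hold.

The homoclinic points of $A$ are dense in $\mathbb T^2$. For each $g\in\mathbb F_p$, choose one, $\mathfrak h_g$, close to $(g/p,0)$. Choose them independently of $\sigma$, and so close that
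$$\mathfrak d(y+\mathfrak h_g)=\mathfrak d(y)+g\quad\text{for all }g,\tag{5.2}$$
outside a set of $y$ of measure at most $\eta$. Each $\mathfrak h_g$ has representatives $\mathfrak h_g^u\in\mathbb Re_u$ and $\mathfrak h_g^s\in\mathbb Re_s$. Hence
$$\operatorname{dist}(A^j\mathfrak h_g,0)=O(\lambda^{-|j|}).\tag{5.3}$$

We next describe a *look-up*. Fix integers $j$ and $n\ge1$. Call the preimages under $A^j$ of the squares of the $n\times n$ grid *tiles*. Suppose each tile is assigned a vector $v$ with $|A^jv|\le\beta^4/n$, where $\beta$ is small.

Work in the coordinate $A^jy$. On each square, take the affine Hamiltonian of the constant field $A^jv$ that vanishes at the centre. Multiply it by a cutoff that vanishes near the boundary and equals $1$ at distance at least $\beta/n$ from the boundary. The derivatives of order $k$ of the product are $O(\beta^4n^{-2}(n/\beta)^k)$. Thus its Hamiltonian field has
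$$C^1\text{ norm }O(\beta^2),\qquad C^2\text{ norm }O(\beta n).\tag{5.4}$$
Its time-one map translates all but a proportion $O(\beta)$ of each tile by the assigned vector.

To perform this look-up on a plateau where $L\vartheta=j$, multiply the field by two functions. The first is a bump in $s$, supported in the plateau, with integral one. The second is a function of $t-j$, supported in $(0,1)$ and equal to $1$ on $[\eta,1-\eta]$. Choose both independently of $\sigma$, and use the same second function for all look-ups. The result is a smooth divergence-free field on $M'$.

Let $V$ be the sum of the following look-ups, performed on disjoint $s$-intervals. The numbers $\xi_r(w)\in[0,\lambda^{-3L/2}]$ will be chosen in §5.6.

**(a)** On the first plateau of slot $r<R'$, use $j=0$, $n=\lfloor\lambda^L\rfloor$ and
$$v=\xi_r(w(y))\,e_u.$$
On the last plateau of the same slot, use the negative of this field. The slot then has no net effect on $y$.

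**(b)** On the plateau $j=\sigma$ of the last slot, for each $i\le K$, use $n=\lfloor\lambda^{T_i}\rfloor$ and
$$v=A^{T_i}\mathfrak h_g^s,\qquad g=-\mathfrak d(A^{T_i}y).$$

**(c)** On the plateau $j=-\sigma$, for each $i\le K$, use $n=\lfloor\lambda^{T_i}\rfloor$ and
$$v=A^{-T_i}\mathfrak h_g^u,\qquad g=\mathfrak d(A^{-T_i}y)+z(A^{-2^{i-1}L}y)\cdot z(A^{2^{i-1}L}y).$$

To assign a vector to a tile, evaluate the formula at its centre. In every case, $|A^jv|=O(\lambda^{-\sigma}/n)$, so we may take $\beta$ to be a constant times $\lambda^{-\sigma/4}$.

On a tile, each argument of $\mathfrak d$ in the relevant formula varies by $O(\lambda^{-\sigma})$, and each argument of $z$ varies by $O(\lambda^{-\sigma}/n_0)$. Therefore, if $t_0\in[\eta,1-\eta]$ and $y$ is uniform, then with probability $1-o(1)$ the look-up adds exactly the vector given by its formula at the current point $y$.

### 5.4. The perturbation is small

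Let $f_*$ be the map (5.1) with $V$ omitted. It is $\mathsf R_a$ composed with the time-one map of
$$\chi(\theta)\bigl(P^{-1}\partial_s+Q^{-1}\vartheta'(s)\partial_t\bigr).$$
Its $C^2$ distance from $\mathsf R_a$ is $O(1/Q)$, with a constant independent of $Q$, $J$ and $\sigma$. Fix $Q$ so large that $f_*$ lies in the ball of half the prescribed radius about $\mathsf R_a$.

By (5.4) and Gronwall's inequality, there are $c,C>0$ such that, for large $\sigma$,
$$\operatorname{dist}_{C^1}(f,f_*)\le e^{-cL},\qquad\|f\|_{C^2}+\|f_*\|_{C^2}\le e^{CL}.$$
Put $t_L=e^{-(C+c)L}$ and $\alpha=c/(C+c)$. Since $\omega$ is increasing and concave,
$$\sup_{0<t\le1}\frac{\min(e^{-cL},e^{CL}t)}{\omega(t)}=\frac{t_L^\alpha}{\omega(t_L)}.$$
The numbers $t_L$ form a geometric sequence, and $\omega$ is not $O(t^\alpha)$. Hence the right side tends to zero along a subsequence. Along it, the $C^{1,\omega}$ distance between $f$ and $f_*$ tends to zero, uniformly in the choice of the $\xi_r(w)$.

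It remains to find a certificate for all large $\sigma$.

### 5.5. Entropy and relations

Given $(\theta,x)$, flow $x$ backward under $Y$ to its last passage $(0,[y,t_0])$ through $s=0$, with $0\le t_0<1$. Put $w_0(\theta,x)=w(y)$. Since $Y$ preserves volume and $\dot s=1$, the variables $\theta,s,y,t_0$ are independent and uniform.

We work on the invariant set
$$X_0=\{\chi(\theta)=1,\ \eta\le t_0\le1-\eta\},$$
which has measure at least $1-3\eta$. On it, $f^P$ advances the flow by one period. If $y^{(k)}$ is the lifted torus coordinate at the start of period $k$, then $w_k=w(A^{kL}y^{(k)})$.

Call $z(A^{kL}y)$ the *cell at site* $kL$. For $j=kL\pm r_i$, call $\mathfrak d(A^jy)$ the *digit at site* $j$. Distinct digit sites are at least $3\sigma$ apart. Every digit site is at least $L/4+3\sigma$ from every cell site.

In period $k$, the $i$-th look-ups (b) and (c) add a point $A^{-j}\mathfrak h_g$ to $y$, where respectively
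$$j=(k-2^{i-1})L-r_i,\qquad j=(k+2^{i-1})L+r_i.$$
Before each look-up, $y$ is uniform. By (5.2), the digit at $j$ increases by $g$ with probability at least $1-\eta-o(1)$. By (5.3) and the separation of sites, any other specified digit or cell changes with probability $o(1)$. The number of look-ups in $N=2^{K+1}$ periods is independent of $\sigma$, so the $o(1)$ errors can be summed.

*Condition (C3).* Fix $\tau=2^i$. The only look-ups writing at sites $-r_i$ and $\tau L+r_i$ are the $i$-th ones in period $\tau/2$. Let $g_-$ and $g_+$ be the initial digits at these sites, and let $z,z'$ be the cells at $0$ and $\tau L$.

Look-up (b) replaces $g_-$ by $g_--g_+$. Look-up (c) then replaces $g_+$ by
$$g_++(g_--g_+)+z\cdot z'=g_-+z\cdot z'.$$
The letter $w_0$ records $z$ and $g_-$. The letter $w_\tau$ records $z'$ and the new digit. So $(w_0,w_\tau)$ satisfies a relation of the form in Lemma 3.1, with probability at least $1-5\eta-o(1)$. This proves (C3).

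*Condition (C2).* Outside a subset of $X_0$ of measure $o(1)$, the cell component of $w_k$ equals $z(A^{kL}y^{(0)})$ for all $0\le k<N$. We claim that each value of this sequence of cells has probability $O(|Z|^{-N})$.

A multiple of a product Fejér kernel majorizes the indicator of any cell, has integral $O(n_0^{-2})$, and has frequencies of sup norm at most $n_0$. For such frequencies, the equation $\sum_{k<N}A^{kL}\mathbf n_k=0$ has only the zero solution.

Indeed, $(\mathbf n\cdot e_u)(\mathbf n\cdot e_s)$ is a fixed multiple of an integral quadratic form with no nonzero integer zeros. Thus a nonzero frequency satisfies $|\mathbf n\cdot e_u|\ge c/n_0$. Since $n_0^2\le\lambda^{L/2}$, the last nonzero term of the sum dominates the others in the direction $e_u$.

The integral of the product of the majorants is therefore the product of their integrals, which proves the claim. It follows that
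$$H(w_0,\dots,w_{N-1})\ge(1-4\eta)N\log|Z|-O(1).$$
Since $m=\log|Z|+O(1)$, condition (C2) holds.

### 5.6. The code

We use the classical Riesz product bound. If $\xi$ is uniform on $[0,1]$, $|\gamma|\ge1$, and $b_0,\dots,b_L$ are complex numbers of modulus at most $1/2$, then
$$\mathbb E\exp\Bigl(\sum_j\operatorname{Re}\bigl(b_je(\gamma\lambda^j\xi)\bigr)\Bigr)\le C_*\exp\Bigl(\sum_j|b_j|^2\Bigr),\tag{5.5}$$
where $C_*$ is absolute.

To prove this, apply $e^x\le(1+x)e^{x^2}$, valid for $|x|\le1/2$. The resulting nonnegative product equals $1$ plus terms whose frequencies have modulus at least $3/4$, because $\lambda>5$. Integrate it against an integrable majorant of $\mathbf 1_{[0,1]}$ whose Fourier transform is supported in $[-1/2,1/2]$.

For $w\in W$, let $\mathcal C_w$ consist of all vectors with entries
$$\zeta(s_n)\,\psi\bigl(\theta+na,\ s_n,\ [\,y+\xi_{r(n)}(w)e_u,\ t_0+L\vartheta(s_n)\,]\bigr),\qquad0\le n<B.$$
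Here $s_n=s+n/P$, and $r(n)$ is the slot containing $s_n$. Entries in the last slot are zero. The parameters range over $\theta\in\mathbb T$, $s\in[0,1-B/P]$, $y\in\mathbb T^2$ and $t_0\in[0,1)$. All these vectors have norm at most $2$.

Consider a point of $X_0$ with $s\le1-B/P$ for which all look-ups (a) act as intended. Its vector $(\zeta\psi)^B$ belongs to $\mathcal C_{w_0}$. Since $B/P\le\eta$, the remaining points have measure at most $5\eta$. Therefore
$$\int\operatorname{dist}(h^B,\mathcal C_{w_0})\le\|h-\zeta\psi\|_2+15\eta\le2\sqrt{3\eta}+16\eta<\varepsilon.$$

It remains to obtain near-orthogonality. Choose all $\xi_r(w)$ independently and uniformly in $[0,\lambda^{-3L/2}]$. Fix $w\ne w'$ and the parameters of two vectors $v\in\mathcal C_w$, $v'\in\mathcal C_{w'}$. Condition on the numbers $\xi_r(w')$.

Group the terms of $\langle v,v'\rangle$ by their slot $r$ and by the integer part $j$ of the height in $v$. At most $R+1$ slots occur. Each group contains at most $2B/(RL)$ nonzero terms. Consequently
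$$RL\,\langle v,v'\rangle=\sum_r\sum_{k\in\mathcal K}\sum_{j=2L}^{3L}\operatorname{Re}\Bigl(b_{r,k,j}\,e\bigl((k\cdot e_u)\lambda^j\xi_r(w)\bigr)\Bigr),$$
where $|b_{r,k,j}|\le4$ and the coefficients do not depend on the $\xi_r(w)$.

For large $L$, (5.5) applies with $\gamma=(k\cdot e_u)\lambda^{L/2}$. Use Hölder's inequality over $k$ and independence over $r$. For $|u|\le1/(8|\mathcal K|)$, this gives
$$\mathbb E\,e^{uRL\langle v,v'\rangle}\le C_*^{R+1}\exp\bigl(64u^2|\mathcal K|^2RL\bigr).$$
Taking $u=\pm\varepsilon/(256|\mathcal K|^2)$ yields
$$\Pr\{|\langle v,v'\rangle|>\varepsilon/2\}\le2C_*^{R+1}e^{-c_*RL},\qquad c_*=\frac{\varepsilon^2}{1024|\mathcal K|^2}.$$

For large $L$, the entries of the codewords are $\lambda^{4L}$-Lipschitz in their five real parameters. Thus a fixed net of at most $\lambda^{21L}$ parameter values approximates every codeword within $o(1)$. Since $|W|\le\lambda^L$, there are at most $\lambda^{44L}$ pairs to check.

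We take $R>44\log\lambda/c_*$, a choice depending only on $\varepsilon$ and $\mathcal K$. For large $L$, the union bound gives numbers $\xi_r(w)$ such that $|\langle v,v'\rangle|\le\varepsilon$ for all codewords of distinct letters. This proves (C1), and completes the proofs of Proposition 5.1 and Theorem B. ∎
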